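# Cyclic vectors, zero sets and invariant subspaces of the Dirichlet spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the classical Dirichlet space and the weighted spaces $D_\alpha$, $0<\alpha\le1$, we characterize the cyclic vectors, characterize the zero sets and inner factors, and classify the shift-invariant subspaces. All three answers come from one explicit nonlinear recursion on the dyadic arcs of the circle. The cyclicity criterion replaces the recently disproved Brown–Shields conjecture.

## 1. Introduction

Fix $0<\alpha\le1$. The space $D_\alpha$ consists of the holomorphic functions on the disc $\mathbb D$ with
$$\|f\|^2=\sum_{j\ge0}(1+j)^\alpha|\hat f(j)|^2<\infty .$$
Thus $D_1$ is the Dirichlet space. An *invariant subspace* is a closed subspace invariant under multiplication by $z$. The one generated by $f$ is $[f]$, and $f$ is *cyclic* if $[f]=D_\alpha$.

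### 1.1. What was known

**Cyclic vectors.** For very regular functions, cyclicity is decided by the size of the boundary zero set. On the ball of $\mathbb C^n$, Torkinejad Ziarati [21] proved this for functions holomorphic across the sphere with a smooth zero set. Sampat [18] has settled the case of all polynomials.

For general $f\in D_1$, Brown and Shields [6] conjectured that $f$ is cyclic exactly when it is outer and its boundary zero set has capacity zero. Sufficient conditions were found in [2, 9, 11]. Chen, Fang and Guo [8] have now disproved the conjecture, and Malman [12] gave smooth counterexamples. This leaves open which functions are cyclic.

**Zero sets.** Carleson [7] and Shapiro–Shields [19] gave sufficient conditions, the latter optimal among conditions on the moduli alone [13]. Hartz and Richter [10] studied singular inner factors. For $\alpha=1$, Borichev, El-Fallah and Kellay [5] gave a necessary and sufficient condition in terms of reproducing kernels of weighted spaces that themselves depend on the sequence.

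**Invariant subspaces.** Every nonzero invariant subspace has the form $[f]$ ([15, 16] for $\alpha=1$, [1] in general). It also has the form $\Theta H^2\cap[g]$ with $\Theta$ inner and $g$ outer [4, 17]. These results do not say when $[f]=[g]$. By [8], inner factors and boundary zero sets do not decide it.

### 1.2. The equation

Let $m$ be normalized arc length and $|I|=m(I)$. Let $\mathcal T_k$ be the set of half-open dyadic arcs of length $2^{-k}$, and $\mathcal T=\bigcup_{k\ge0}\mathcal T_k$. An arc $I$ has children $I_\pm$, parent $\hat I$ and midpoint $\zeta_I$. The mean over $I$ is $\langle\cdot\rangle_I$. Put
$$Q_I=\{r\zeta:\zeta\in I,\ 1-|I|\le r\le1\},\quad T_I=Q_I\setminus(Q_{I_+}\cup Q_{I_-}),\quad z_I=(1-|I|)\zeta_I\in T_I,$$
$$s=1-\alpha,\qquad\lambda=2^\alpha,\qquad\psi(y)=\log\big(1+\lambda(e^y-1)\big),\qquad\phi(y)=\psi(y)-y .$$

For a finite positive measure $\nu$ on $\overline{\mathbb D}$, put $N(I)=\nu(Q_I)/|I|$ and $n(I)=\nu(T_I)/|I|$. A **$\nu$-solution** is a function $Y:\mathcal T\to[0,\infty)$ with
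$$Y(I)=N(I)+\sum_{J\subsetneq I}\frac{|J|}{|I|}\,\phi(Y(J))\qquad(I\in\mathcal T).\tag{1}$$
Every solution satisfies the recursion
$$Y(I)=n(I)+\tfrac12\psi(Y(I_+))+\tfrac12\psi(Y(I_-)).\tag{2}$$
For an inner function $\Theta$ with zeros $z_j$ and singular measure $\sigma$, put $\nu_\Theta=\sigma+\sum_j(1-|z_j|)\delta_{z_j}$. Inner functions are taken modulo unimodular constants.

### 1.3. New results

Let $t\ge1$ and let $\mathcal A\subset\mathcal T$ be finite. Set $S=0$ on all generations deeper than those of $\mathcal A$, and compute upwards:
$$S(I)=t\quad(I\in\mathcal A),\qquad S(I)=\min\big\{t,\ \tfrac12\psi(S(I_+))+\tfrac12\psi(S(I_-))\big\}\quad(I\notin\mathcal A).$$
Put $\Gamma_t(\mathcal A)=S(\mathbb T)$. For infinite $\mathcal A$, take the increasing limit over finite subfamilies. For $t=1$ this is a recursion of the kind that estimates ordinary capacity on a tree [14]. The new feature is that $t$ grows with the level of $f$.

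**Theorem A (cyclic vectors).** *A function $f\in D_\alpha$ is cyclic if and only if it is outer and*
$$\lim_{t\to\infty}\Gamma_t\big(\{I:\langle\log|f|\rangle_I<-t\}\big)=0 .$$
*The same holds with $\liminf$ in place of $\lim$.*

**Theorem B (inner factors and zero sets).** *An inner function $\Theta$ is the inner factor of a function in $D_\alpha$ if and only if a $\nu_\Theta$-solution exists.*

*For a sequence $(z_j)$ in $\mathbb D$ with $|z_j|\to1$, put $n(I)=|I|^{-1}\sum_{z_j\in T_I}(1-|z_j|)$. The following are equivalent.*

1. *$(z_j)$ is the zero sequence of a function in $D_\alpha$.*
2. *$\sup_kY^{(k)}(\mathbb T)<\infty$, where $Y^{(k)}$ is computed by (2) starting from $0$ on $\mathcal T_k$.*
3. *There is $w:\mathcal T\to(0,1]$ with $2^{-\alpha}\le w(I)/w(\hat I)\le1$ and*
$$\sum_{I\ne\mathbb T}|I|^{1-\alpha}\Big[w(I)\,\#\{j:z_j\in T_I\}+\Big(\sqrt{w(\hat I)}-\sqrt{w(I)}\Big)^2\Big]<\infty .$$

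Now let $0\ne f\in D_\alpha$ have inner factor $\Theta_f$, with associated $\nu_f,N_f,n_f$. Define
$$a_f(I)=\exp\big(\langle\log|f|^2\rangle_I-N_f(I)\big),\qquad d_f(I)=\langle|f|^2\rangle_I-a_f(I)\ge0,$$
$$E_f(I)=|I|^{-s}\sum_{J\subseteq I}|J|^sd_f(J),\qquad y_f=\log(1+E_f/a_f).$$
Start (2), with $n=n_f$, from the values $y_f$ on $\mathcal T_k$. We shall see that as $k\to\infty$ the results decrease to a $\nu_f$-solution $Y_f$.

Call a $\nu$-solution $Y$ **saturated** if no other $\nu$-solution $Y'$ satisfies $Y\le Y'\le CY$ for a constant $C$. With $K=600$, put
$$u_I(z)=\frac{|I|}{1-\bar z_Iz},\qquad G_Y=\exp\Big(-K\sum_I\phi(Y(I))\,u_I\Big).$$

**Theorem C (invariant subspaces).** *The map $(\Theta,Y)\mapsto[\Theta G_Y]$ is a bijection from the pairs consisting of an inner function $\Theta$ and a saturated $\nu_\Theta$-solution $Y$ onto the nonzero invariant subspaces of $D_\alpha$. Its inverse sends $[f]$ to $(\Theta_f,Y_f)$. For nonzero $f,g\in D_\alpha$,*
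$$g\in[f]\iff\Theta_f\text{ divides }\Theta_g\ \text{ and }\ Y_f\le Y_g .$$

**Corollary D.** *A Lipschitz outer function with zero set $Z\subset\mathbb T$ is cyclic if and only if (1) with $\nu=0$ has no nonzero solution supported on the arcs whose closures meet $Z$. There is an outer $f\in A^\infty(\mathbb D)$ whose zero set has logarithmic capacity zero and which is cyclic in no $D_\alpha$ with $\alpha>0$.*

So the Brown–Shields conjecture fails in every $D_\alpha$, $0<\alpha\le1$.

Beyond standard Hardy space theory, the proofs quote two results. The surjectivity in Theorem C uses that every nonzero invariant subspace is singly generated. The example in Corollary D uses the Taylor–Williams theorem.

Several ideas are borrowed. Tree models for Dirichlet spaces come from [3], and concave tree recursions from [14]. The function $\ell$ and the cut-offs below come from [1, 17]. The function $G_Y$ is modelled on the classical outer functions attached to Carleson sets. The telescoping arguments are of Bellman type.

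## 2. Preliminaries

Implicit constants depend only on $\alpha$. Both $\phi$ and $\psi$ are increasing, have negative second derivative and vanish at $0$. Hence they are subadditive, and $\psi(Cy)\le C\psi(y)$ and $\phi(Cy)\le C\phi(y)$ for $C\ge1$. Also
$$\min(1,y)\lesssim\phi(y)\le\min(1,y),\qquad\phi(\infty)=\log\lambda,\qquad\psi'=\lambda e^{-\phi},\qquad|I_\pm|^s=\tfrac\lambda2|I|^s .$$
A *subsolution* or *supersolution* is a nonnegative function satisfying (2) with $\le$ or $\ge$, respectively. We abbreviate $Y(I_\pm)$ to $Y_\pm$.

Let $\mathcal RY$ be the right side of (1). If $Y_0\le\mathcal RY_0$, $\mathcal RY_1\le Y_1$ and $Y_0\le Y_1$, then the iterates $\mathcal R^jY_0$ increase to a solution between $Y_0$ and $Y_1$. We call this *monotone iteration*.

Write $z=(1-\delta)\zeta$ and $d\Lambda=\delta^{-1-\alpha}\,d\delta\,dm(\zeta)$. Put $D(f)=\sum j^\alpha|\hat f(j)|^2$. By Parseval's identity,
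$$D(f)\asymp\int\delta^2|f'|^2d\Lambda\asymp\int|f(z)-f(\zeta)|^2d\Lambda\asymp\iint\frac{|f(\xi)-f(\zeta)|^2}{|\xi-\zeta|^{1+\alpha}}\,dm\,dm.\tag{3}$$
A closed subspace contains the pointwise limits of its norm-bounded sequences, because these converge weakly.

**Lemma 1** ([1, 17]). *If $f,g\in D_\alpha$ and $|g|\le C|f|$ on $\mathbb D$, then $g\in[f]$.*

*Proof.* Let $h=g/f$ and $h_r(z)=h(rz)$. Then $h_rf=g_r+h_r(f-f_r)$ lies in $[f]$. We have $|(h_r)'|\le C/(1-r)$, and Parseval gives $\int\delta^2|f-f_r|^2d\Lambda\lesssim(1-r)^2D(f)$. So $h_rf$ is bounded in norm, and it tends to $g$ pointwise. ∎

Let $3L$ be the union of $L$ and its neighbours of the same generation. Put
$$\mathcal N(z)=\{L\in\mathcal T:|L|\ge\delta,\ \zeta\in3L\}.$$
This family is closed under taking ancestors. For $b:\mathcal T\to[0,\infty)$ put
$$X[b](z)=\sum_{L\in\mathcal N(z)}\frac{\delta}{|L|}\,b(L).$$
The smallest $L\in\mathcal N(z)$ with $\xi\in Q_L$ has $|L|\asymp|1-\bar\xi z|$. Hence, for every finite positive measure $\nu$,
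$$\Pi\nu(z):=\int\frac{\delta\,d\nu(\xi)}{|1-\bar\xi z|^2}\asymp X[N](z).\tag{4}$$

Given $Y:\mathcal T\to[0,\infty)$, put
$$\Sigma(z)=\sum_{L\in\mathcal N(z)}\phi(Y(L)),\qquad w(I)=\exp\Big(-\sum_{J\supseteq I}\phi(Y(J))\Big).$$
Then $e^{-\Sigma(z)}\le w(L)$ for all $L\in\mathcal N(z)$.

**Lemma 2.**

(a) *For $V\ge0$ on $\mathbb T$, $\ \int X[b]^2\,V(\zeta)\,d\Lambda\lesssim\sum_L|L|^sb(L)^2\langle V\rangle_{3L}$.*

(b) *$\int_{\mathbb T}\sup_\delta\big(\delta^{-\alpha}X[b]\big)\,dm\lesssim\sum_L|L|^sb(L)$.*

(c) *If $b=0$ wherever $Y\le1$, then for all $\zeta$ and $0<\varepsilon\le1$,*
$$\int_0^1X[b]\,e^{-\varepsilon(X[b]+\Sigma)}\,\frac{d\delta}\delta\lesssim\varepsilon^{-2}.$$

*Proof.* (a) Cauchy–Schwarz gives $X[b]^2\lesssim\sum_{\mathcal N(z)}(\delta/|L|)^{3/2}b(L)^2$. Integrate.

(b) Use $\delta^{1-\alpha}/|L|\le|L|^{-\alpha}$.

(c) Consider the interval of $\delta$ on which $\mathcal N(z)$ contains exactly $j$ arcs with $Y>1$. There $X[b]$ is a constant multiple of $\delta$, and $\Sigma\ge j\phi(1)$. The interval contributes at most $\varepsilon^{-1}e^{-\varepsilon j\phi(1)}$. Sum over $j$. ∎

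## 3. From solutions to functions

For $\rho:\mathcal T\to[0,\infty)$ write $\nu_\rho=\sum_I|I|\rho(I)\delta_{z_I}$.

**Proposition 3.** *Let $Y$ be a $(\nu_\Theta+\nu_\rho)$-solution. Put*
$$\tau=\rho+\phi(Y),\qquad G=\exp\Big(-K\sum\tau(I)u_I\Big),\qquad\Phi=\Theta G .$$
*Then $G$ is outer, $|G|\le e^{-4\Sigma}$, and*
$$D(\Phi)+\int|\Phi|^2\,X[Y+\sqrt\rho\,]^2\,d\Lambda\lesssim Y(\mathbb T).$$
*If $Y(I_0)\le1$ and $\Phi^{I_0}$ is formed using only $\nu_\Theta|_{Q_{I_0}}$ and the arcs $I\subseteq I_0$, then $D(\Phi^{I_0})\lesssim|I_0|^sY(I_0)$.*

*Proof.* **A flow estimate.** Put $\mu(I)=|I|^sw(I)Y(I)$. Since $\psi(y)\ge y\psi'(y)=\lambda ye^{-\phi(y)}$, recursion (2) gives
$$\mu(I)\ge|I|^sw(I)\rho(I)+\mu(I_+)+\mu(I_-).\tag{5}$$
By induction on the number of generations, for any $b\ge0$ the sum $\sum\mu(I)b(I)$ is at most $\mu(\mathbb T)$ times the supremum of the sums of $b$ along chains. Take $b=w\phi(Y)$. Its chain sums are at most $1$, because $b(I)\le w(\hat I)-w(I)$, where $w(\hat{\mathbb T}):=1$. Also telescoping (5), we obtain
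$$\sum_I|I|^s\big(w\rho+w^2Y\phi(Y)\big)(I)\le2Y(\mathbb T).\tag{6}$$

**Pointwise bounds.** We have
$$\delta|u_I'|\le\frac{\delta|I|}{|1-\bar z_Iz|^2},\qquad\operatorname{Re}u_I\ge\frac{|I|\max(\delta,|I|)}{|1-\bar z_Iz|^2}.$$
Since $\sum|I|\tau(I)<\infty$, monotone convergence shows that $\log|G|$ is the Poisson integral of an integrable function. So $G$ is outer. For $L\in\mathcal N(z)$ we have $|1-\bar z_Lz|\le12|L|$, so $K\operatorname{Re}u_L\ge4$. Hence
$$|G|\le e^{-4\Sigma},\qquad|G|\le e^{-2\Sigma-\Pi\nu_\tau},\qquad\delta\sum\tau(I)|u_I'|\le\Pi\nu_\tau.\tag{7}$$

The standard estimate for inner functions is $|\Theta|\le e^{-\Pi\nu_\Theta/2}$. A single zero contributes at most $1$ to $\Pi\nu_\Theta$, so the product rule gives $\delta|\Theta'|\lesssim\Pi\nu_\Theta\,e^{-\Pi\nu_\Theta/2}$. By (1),
$$(\nu_\Theta+\nu_\tau)(Q_I)=|I|\psi(Y(I))\asymp|I|Y(I).$$
So by (4), for some $c\in(0,\frac12]$,
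$$|\Phi|\le e^{-2\Sigma-cX[Y]},\qquad\delta|\Phi'|\lesssim X[Y]\,e^{-2\Sigma-cX[Y]}.$$

**Integration.** It remains to integrate $X[Y+\sqrt\rho\,]^2e^{-4\Sigma-2cX[Y]}$. Split $Y=Y'+Y''$, where $Y'=Y1_{\{Y\le1\}}$. We have
$$e^{-\Sigma}X[Y'+\sqrt\rho\,]\le X[wY'+w\sqrt\rho\,],$$
so Lemma 2(a) and (6) handle this part. For the other part,
$$X[Y'']^2e^{-4\Sigma-2cX[Y]}\le X[w^2Y'']\cdot X[Y'']e^{-c(X[Y'']+\Sigma)}.$$
By Lemma 2(b),(c) and (6), its integral is $\lesssim\sum|L|^sw(L)^2Y''(L)\lesssim Y(\mathbb T)$.

**The local statement.** Repeat the argument with $I_0$ as root, forming $w$ and $\Sigma$ from the arcs inside $I_0$. The bound in (6) becomes $2|I_0|^sY(I_0)$. The only other arcs that enter $X$ are the ancestors $L$ of $I_0$, with coefficients $\lesssim|I_0|Y(I_0)/|L|$. By Lemma 2(a) they contribute $\lesssim|I_0|^sY(I_0)^2$. ∎

## 4. From functions to solutions

Fix $0\ne f\in D_\alpha$, put $W=|f|^2$ on $\mathbb T$, and drop the subscript $f$ from $a,d,E,N,n$. For $x,c>0$ let
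$$\ell(x,c)=x-c-c\log(x/c)\ge0 .$$
This function is convex in $x$ and decreases when either variable moves towards the other. Hence $\ell(x\wedge M,c\wedge M)\le\ell(x,c)$. From $\ell(xe^t,c)\ge0$ we get
$$ct\le\ell(x,c)+x(e^t-1).\tag{8}$$
For any mean, $\langle W\rangle-\exp\langle\log W\rangle=\min_c\langle\ell(W,c)\rangle$. Let $d^*(L)$ be this quantity for the mean over $3L$.

Let $P_z$ be the Poisson integral and $\Delta_f(z)=P_z[W]-|f(z)|^2$. If $f(z)\ne0$, then for every $c>0$,
$$P_z[\ell(W,c)]+c\log|\Theta_f(z)|^{-2}=\Delta_f(z)+\ell(|f(z)|^2,c).\tag{9}$$
Take $c=|f(z)|^2$ and apply (4) to the measure $\ell(W,c)\,dm+c\,\nu_f$. This gives
$$\Delta_f(z)\gtrsim\sum_{L\in\mathcal N(z)}\frac\delta{|L|}\big(\langle\ell(W,c)\rangle_L+cN(L)\big)=\sum_{L\in\mathcal N(z)}\frac\delta{|L|}\big(d(L)+\ell(a(L),c)\big).\tag{10}$$

**Lemma 4.** *We have $\sum_L|L|^s(d+d^*)(L)\lesssim D(f)$. Moreover, $[f]$ has a bounded generator.*

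*Proof.* Put $A(\delta)=\int\Delta_f((1-\delta)\zeta)\,dm(\zeta)$. Then $A(\delta)\asymp\sum_j\min(1,j\delta)|\hat f(j)|^2$, so
$$D(f)\asymp\int_0^1A(\delta)\,\delta^{-1-\alpha}d\delta\quad(\alpha<1),\qquad D(f)\asymp\sup_\delta A(\delta)/\delta\quad(\alpha=1).$$
If $\zeta\in L$ and $|L|\ge\delta$, all the arcs making up $3L$ lie in $\mathcal N(z)$. Integrating (10) in $\zeta$ therefore gives $A(\delta)\gtrsim\delta\sum_{|L|\ge\delta}(d+d^*)(L)$. The first claim follows.

For $M\ge1$ let $f_M$ have the same inner factor as $f$, with $|f_M|^2=W\wedge M$ on $\mathbb T$. Minimizing (9) over $c$ shows $\Delta_{f_M}\le\Delta_f$, so $D(f_M)\lesssim D(f)$. Also $|f_1|\le|f|$, $|f_M|\le\sqrt M|f_1|$, and $f_M\to f$ pointwise. By Lemma 1, $[f]=[f_1]$. ∎

Call $F$ an *energy with density* $q\ge0$ if $F(I)=|I|^{-s}\sum_{J\subseteq I}|J|^sq(J)$ and $F(\mathbb T)<\infty$. Then
$$F(I)=q(I)+\tfrac\lambda2(F_++F_-),\qquad\sum_{I\in\mathcal T_k}|I|^sF(I)\to0 .$$
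By Lemma 4, $E$ is an energy and $E(\mathbb T)\lesssim D(f)$.

**Lemma 5.** *Let $F$ be an energy with density $q$, and let $y=\log(1+(E+F)/a)$.*

(a) *$y$ is a $(\nu_f+\nu_\rho)$-solution for some $\rho\ge e^{-y}q/a$.*

(b) *Let $Y_k$ equal $y$ on generations $\ge k$ and satisfy (2), with $n=n_f$, on the others. Then $Y_k$ decreases to a $\nu_f$-solution $Y_f\le y_f$ that does not depend on $F$.*

(c) *Suppose $Y$ is a subsolution for $n_f$ on the arcs inside $I$, and*
$$\sum_{J\in\mathcal T_k,\,J\subseteq I}|J|^sa(J)\big(e^{Y(J)}-1\big)\to0 .$$
*Then $Y(I)\le y_f(I)$. If $I=\mathbb T$, then $Y\le Y_f$.*

*Proof.* Note that $a(I)=e^{-n(I)}\sqrt{a_+a_-}$ and $\frac12(a_++a_-)\le\langle W\rangle_I=a(I)+d(I)$. For any $Y\ge0$ put $b=a(e^Y-1)$. The arithmetic–geometric mean inequality gives
$$a(I)\,e^{n(I)+\frac12\psi(Y_+)+\frac12\psi(Y_-)}=\sqrt{(a_++\lambda b_+)(a_-+\lambda b_-)}\le a(I)+d(I)+\tfrac\lambda2(b_++b_-).\tag{11}$$

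(a) For $Y=y$ the right side of (11) is $ae^y-q$. Hence
$$\rho:=y-n-\tfrac12\psi(y_+)-\tfrac12\psi(y_-)\ge e^{-y}q/a .$$
Iterating this identity yields (1) for $\nu_f+\nu_\rho$, provided that $y\ge N$ and $\sum_{\mathcal T_k}|J|(y-N)(J)\to0$. Now
$$(y-N)(J)=\log(a+E+F)(J)-\langle\log W\rangle_J,$$
$$\langle W\rangle_J\le(a+E+F)(J)\le\langle W\rangle_J+(E+F)(J).$$
The lower bound gives $y\ge N$. The upper bounds, viewed as step functions $W_k$ on $\mathcal T_k$, tend to $W$ in $L^1$. So $\limsup\int\log W_k\le\int\log(W+\eta)$ for every $\eta>0$. Let $\eta\to0$.

(b), (c) For a subsolution, (11) gives $b\le d+\frac\lambda2(b_++b_-)$. Iteration and the hypothesis of (c) give $b(I)\le E(I)$, that is, $Y(I)\le y_f(I)$.

By (a), $Y_k$ is a $(\nu_f+\nu_{\rho_k})$-solution, where $\rho_k$ is the restriction of $\rho$ to generations $\ge k$. The $Y_k$ decrease, and by dominated convergence their limit is a $\nu_f$-solution. By monotonicity of (2), this limit is the largest subsolution below $y$. But every subsolution below $y$ satisfies the hypothesis of (c), and so lies below $y_f$. The limit is therefore the largest subsolution below $y_f$. This proves (b) and the rest of (c). ∎

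**Proof of Theorem B.** If $\Theta=\Theta_f$, then $Y_f$ is a $\nu_\Theta$-solution. Conversely, a solution $Y$ gives $\Theta G_Y\in D_\alpha$ by Proposition 3.

The functions $Y^{(k)}$, extended by $0$, increase with $k$ and lie below every solution. If they are bounded at $\mathbb T$, then the Blaschke condition holds and their limit is a solution. So conditions 1 and 2 are equivalent.

By concavity,
$$\psi(y)=\min_{1/\lambda\le\theta\le1}\big(\lambda\theta y+\psi^*(\theta)\big),\qquad\psi^*(\theta):=\sup_{y\ge0}\big(\psi(y)-\lambda\theta y\big)\asymp(1-\theta)^2 .$$
Insert this in (2), with $\theta=w(I)/w(\hat I)$. It follows that $Y^{(k)}(\mathbb T)$ is the minimum of
$$\sum_{|I|>2^{-k}}|I|^sw(I)n(I)+\lambda^{-1}\sum_{I\ne\mathbb T}|I|^sw(\hat I)\,\psi^*\big(w(I)/w(\hat I)\big)$$
over all weights with $w(\mathbb T)=1$ and ratios in $[1/\lambda,1]$. These weights form a compact set under pointwise convergence, and $n(I)\asymp\#\{j:z_j\in T_I\}$. With Fatou's lemma, this shows that conditions 2 and 3 are equivalent. ∎

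We need two further properties of $Y_f$.

**Lemma 6 (Hardy inequality).** *For $Y=Y_f$,*
$$\sum_{Y(I)\le1}|I|^sa(I)Y(I)^2+\sum_{Y(I)>1}|I|^sa(I)e^{Y(I)/2}<\infty .$$

*Proof.* Put $x=e^{Y/2}-1$ and $b=ax\le E$. By (2) and $a\le\sqrt{a_+a_-}$,
$$ae^{Y/2}\le\Big(\prod_\pm a_\pm e^{\psi(Y_\pm)/2}\Big)^{1/2}\le\tfrac12\sum_\pm a_\pm e^{\psi(Y_\pm)/2}.$$
Hence $b\le d+\frac12\sum_\pm(\lambda b_\pm-a_\pm\chi_\pm)$, where
$$\chi=1+\lambda x-\sqrt{1+2\lambda x+\lambda x^2}\asymp\frac{x^2}{1+x}.$$
Multiply by $|I|^s$ and telescope. Since $\sum_{\mathcal T_k}|I|^sb(I)\to0$, we get $\sum_{I\ne\mathbb T}|I|^sa(I)\chi(I)\le\lambda E(\mathbb T)$. ∎

**Lemma 7 (domination).** *Let $Y$ be a $\nu$-solution with $\nu\le\nu_f$. If $a\min(1,Y)\le F$ for some energy $F$, then $Y\le Y_f$.*

*Proof.* For $M\ge1$ put $y=\log(1+(E+e^MF)/a)$. By concavity,
$$y\ge\log\big(1+e^M\min(1,Y)\big)\ge M\min(1,Y)\ge\min(M,Y).$$
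So $\phi(y)\ge\theta\phi(Y)$ with $\theta=\phi(M)/\log\lambda<1$. Lemma 5(a) and (1) now give $y\ge\theta Y$. By concavity $\theta Y$ is a subsolution for $n_f$, so Lemma 5(c) gives $\theta Y\le Y_f$. As $M\to\infty$, $\theta\to1$. ∎

## 5. The subspace generated by a function

**Proposition 8.** *If $0\ne g\in[f]$, then $\Theta_f$ divides $\Theta_g$ and $Y_f\le Y_g$.*

*Proof.* Divisibility holds because $\Theta_fH^2$ is closed in $H^2$.

For a nonzero polynomial $p$ we have $\nu_{pf}\ge\nu_f$ and $a_{pf}\le\|p\|_\infty^2a_f$. So Lemma 5(c) gives $Y_f\le y_{pf}$, and therefore
$$\langle|pf|^2\rangle_I\min(1,Y_f(I))\le d_{pf}(I)+a_{pf}(I)Y_f(I)\le2E_{pf}(I).$$
Write $g=\sum_{j\ge1}p_jf$ with $\|p_jf\|^2\le C4^{-j}$. Then $|g|^2\le\sum2^j|p_jf|^2$ almost everywhere, so
$$a_g\min(1,Y_f)\le2\sum_j2^jE_{p_jf}.$$
The right side is an energy by Lemma 4. Apply Lemma 7 to $g$. ∎

**Proposition 9.** $[f]=[\Theta_fG_{Y_f}]$.

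*Proof.* **Step 1: $\Theta_fG_{Y_f}\in[f]$.** Let $q(I)$ be the sum of $d^*(L)$ over the arcs $L$ with $|L|=|I|$ and $I\subseteq3L$. By Lemma 4 it is the density of an energy. Take the corresponding $y,\rho,Y_k,\rho_k$ from Lemma 5. Let $\Phi_k$ be the function that Proposition 3 attaches to $\Theta_f,\rho_k,Y_k$.

The $\Phi_k$ are bounded in norm and tend pointwise to $\Theta_fG_{Y_f}$. The exponents of $\Phi_k$ and $\Phi_0$ differ in only finitely many terms, so $|\Phi_k|\le C_k|\Phi_0|$. It therefore suffices to show $\Phi_0\in[f]$.

Put $U=\log W$ and
$$\omega(L)=\big\langle|U-\langle U\rangle_{3L}|\big\rangle_{3L},\qquad\kappa=\kappa(L)=\log\langle W\rangle_{3L}-\langle U\rangle_{3L}.$$
With $V=U-\log\langle W\rangle_{3L}$ we have
$$\kappa=\langle e^V-1-V\rangle_{3L}\gtrsim\langle\min(|V|,V^2)\rangle_{3L}.$$
Hence $\omega(L)\lesssim\kappa+\sqrt\kappa$.

Among the arcs making up $3L$, choose $L'$ with $\langle U\rangle_{L'}\le\langle U\rangle_{3L}$. Then $q(L')\ge d^*(L)\ge a(L')(e^\kappa-1)$. This gives $y(L')\ge\kappa$ and $\rho(L')\ge\kappa e^{-y(L')}$. Considering the cases $y(L')\ge1$ and $y(L')<1$, we obtain
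$$\omega(L)\lesssim y(L')+\sqrt{\rho(L')}.$$

Let $h_M$ be outer, with $h_M(0)>0$ and $|h_M|=\min(1,M|f|)$ on $\mathbb T$. Then $\log|h_M|$ is a $1$-Lipschitz function of $U$. Differentiating the Herglotz integral gives $\delta|h_M'(z)|\lesssim P_z[|U-c|]$ for every constant $c$.

Let $L_0\subset L_1\subset\cdots$ be the dyadic arcs of length $\ge\delta$ that contain $\zeta$, and take $c=\langle U\rangle_{3L_0}$. By (4) and telescoping of means,
$$\delta|h_M'|\lesssim\sum_j2^{-j}\sum_{i\le j}\omega(L_i)\lesssim\sum_j2^{-j}\omega(L_j)\lesssim X[y+\sqrt\rho\,].$$
By Proposition 3, $\Phi_0h_M$ is bounded in norm as $M\to\infty$. It tends pointwise to $\Phi_0$, and $|\Phi_0h_M|\le M|f|$ on $\mathbb D$. Hence $\Phi_0\in[f]$.

**Step 2: $f\in[\Theta_fG_{Y_f}]$.** By Proposition 8 the pair $(\Theta_f,Y_f)$ depends only on $[f]$. So by Lemma 4 we may assume that $f$ is bounded. Write $Y=Y_f$, $G=G_Y$ and $\tau=\phi(Y)$, and put $b(L)=\nu_\tau(Q_L)/|L|\le2Y(L)$. We claim that
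$$\int|f|^2|G|^{2\varepsilon}X[b]^2\,d\Lambda\le C_f\,\varepsilon^{-2}\qquad(0<\varepsilon\le1).\tag{12}$$
Split $b=b'+b''$ with $b'=b1_{\{Y\le1\}}$.

Since $X[b']\lesssim1$, (3) and Lemma 2(a) give
$$\int|f|^2X[b']^2d\Lambda\lesssim D(f)+\sum_{Y(L)\le1}|L|^sY(L)^2\langle W\rangle_{3L}.$$
For $c=\exp\langle\log W\rangle_{3L}$, Jensen's inequality gives $\ell(\langle W\rangle_L,c)\le3d^*(L)$. Then (8) with $t=1$ gives
$$\langle W\rangle_{3L}=c+d^*(L)\lesssim(a+d+d^*)(L).$$
So the sum is finite by Lemmas 4 and 6.

For $b''$, apply (8) with $c=|f(z)|^2$, $x=a(L)$ and $t=Y(L)/2$. By (10),
$$|f(z)|^2X[b''](z)\lesssim\Delta_f(z)+X\big[ae^{Y/2}1_{\{Y>1\}}\big](z).$$
Moreover,
$$\delta^{-\alpha}\Delta_f(z)\le\delta^{-\alpha}P_z\big[|f-f(\zeta)|^2\big]\lesssim\int\frac{|f(\xi)-f(\zeta)|^2}{|\xi-\zeta|^{1+\alpha}}\,dm(\xi).$$
By (3), Lemma 2(b) and Lemma 6, the function $\sup_\delta\delta^{-\alpha}|f|^2X[b'']$ is integrable on $\mathbb T$. By (4), (7) and Lemma 2(c),
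$$\int_0^1|G|^{2\varepsilon}X[b'']\,\frac{d\delta}\delta\lesssim\varepsilon^{-2}.$$
This proves (12).

Let $G_k$ be defined like $G$, using only generations $\ge k$. Then $|G_k|\le\min(1,C_k|G|)$, $\delta|G_k'|\lesssim X[b]$, and $G_k\to1$. For fixed $\varepsilon$, (12) shows that $fG^\varepsilon G_k$ is bounded in norm. These functions lie in $[\Theta_fG]$ by Lemma 1, and hence so does $fG^\varepsilon$.

Finally, $\delta|(G^\varepsilon)'|\lesssim\varepsilon|G|^\varepsilon X[b]$. By (12), $fG^\varepsilon$ stays bounded in norm as $\varepsilon\to0$. Therefore $f\in[\Theta_fG]$. ∎

## 6. Proof of Theorem C

If $\Theta_f$ divides $\Theta_g$ and $Y_f\le Y_g$, then $|\Theta_gG_{Y_g}|\le|\Theta_fG_{Y_f}|$. So $g\in[f]$ by Lemma 1 and Proposition 9. The converse is Proposition 8.

Each $Y_f$ is saturated. Indeed, a $\nu_f$-solution $Y'\le CY_f$ satisfies $a_fY'\le CE_f$, so $Y'\le Y_f$ by Lemma 7. Since every nonzero invariant subspace is some $[f]$, the map in Theorem C is onto.

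It remains to show that if $Y$ is a saturated $\nu_\Theta$-solution and $\Phi=\Theta G_Y$, then $Y_\Phi=Y$. By saturation it suffices to prove $Y\le Y_\Phi\le CY$.

**Step 1: $Y\le Y_\Phi$.** Take $\mu$ as in (5). We first show that $\sum_{\mathcal T_k}w\mu\to0$. These sums decrease in $k$. If their limit is positive, then for small $\eta>0$ the decreasing limit
$$\beta(I)=\lim_k\sum_{J\in\mathcal T_k,\ J\subseteq I,\ w(J)\ge\eta}\mu(J)$$
has $\beta(\mathbb T)>0$. Also $\beta=\beta_++\beta_-$, $\beta\le\mu$, and $\beta=0$ where $w<\eta$.

Put $v(I)=\eta|I|^{-s}w(I)^{-2}\beta(I)\le Y(I)$. Since $\psi'(2Y)\ge\lambda e^{-2\phi(Y)}$,
$$v(I)=\tfrac\lambda2\sum_\pm e^{-2\phi(Y_\pm)}v_\pm\le\tfrac12\sum_\pm\big(\psi(Y_\pm+v_\pm)-\psi(Y_\pm)\big).$$
Moreover, $\sum_{\mathcal T_k}|J|v(J)\le\eta^{-1}2^{-k\alpha}\beta(\mathbb T)\to0$. Iterating gives $Y+v\le\mathcal R(Y+v)$. Since $\mathcal R(2Y)\le2Y$, monotone iteration yields a solution between $Y+v$ and $2Y$. This contradicts saturation.

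By (7), $\log|G_Y(\zeta)|^{-2}\ge2\sum_{J\ni\zeta}\phi(Y(J))$ almost everywhere. Averaging over $I$ and using (1) gives $a_\Phi\le w^2e^{-Y}$. Hence
$$|I|^sa_\Phi(I)\big(e^{Y(I)}-1\big)\le w(I)\mu(I),$$
and Lemma 5(c) gives $Y\le Y_\Phi$.

**Step 2: $Y_\Phi\le CY$.** By (1) it suffices to show $\phi(Y_\Phi)\lesssim\phi(Y)$. This is clear where $Y>1$. Fix $I$ with $Y(I)\le1$, and let $g=\Phi^I$ as in Proposition 3. The outer factor $G^I$ of $g$ satisfies
$$\int\log|G^I|^{-1}dm=-\log G^I(0)\lesssim|I|Y(I).$$
So $a_g(I)\gtrsim1$, and
$$y_g(I)\lesssim E_g(I)\lesssim|I|^{-s}D(g)\lesssim Y(I).$$
It is now enough to show that $v:=\max(Y_\Phi-y_g,0)$ vanishes at $I$. If $I=\mathbb T$, then $g=\Phi$ and this is clear. Assume $I\ne\mathbb T$.

On arcs inside $I$, the functions $g$ and $\Phi$ have the same $N$ and $n$. If $J\subset I$ shares no endpoint with $I$, then $|\Phi/g|$ is bounded below on $J$. So $a_g\le C_Ja_\Phi$ on the arcs inside $J$, and Lemma 5(c) gives $v(J)=0$.

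Since $y_g$ is a supersolution and $\psi$ is subadditive, $v\le\frac12\psi(v_+)+\frac12\psi(v_-)$ inside $I$. Let $J_1\supset J_2\supset\cdots$ be the proper dyadic subarcs of $I$ at one of its endpoints, and put $v_k=v(J_k)$. Then $v_k\le\frac12\psi(v_{k+1})$.

Suppose $v_1>0$. Since $\frac12\psi(x)<x$ for $x>0$, the $v_k$ increase to infinity. Since $\psi(x)\le x+1$, we have $v_{k+1}-1\ge2(v_k-1)$. So $|J_k|v_k\not\to0$. But $y_g\ge N$, so by (1),
$$|J_k|v_k\le\sum_{L\subsetneq J_k}|L|\phi(Y_\Phi(L))\to0 .$$
This contradiction shows that $v$ vanishes at both children of $I$, and hence at $I$. ∎

## 7. Proof of Theorem A

Let $\mathcal A_t=\{I:\langle\log|f|\rangle_I<-t\}$.

**Sufficiency.** Let $f$ be outer with $\liminf\Gamma_t(\mathcal A_t)=0$, and let $Y=Y_f$. Fix $t\ge1$ with $\Gamma_t(\mathcal A_t)<t$. Let $S$ be the limit function defining $\Gamma_t(\mathcal A_t)$; it obeys the same rules as in the finite case.

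Let $\mathcal S$ be the set of maximal arcs with $S=t$. Let $\mathcal U$ be the set of arcs contained in no member of $\mathcal S$. On $\mathcal U$ we have $a\ge e^{-2t}$, and both $S$ and $Y$ satisfy (2) with $n=0$.

Put $v=\max(Y-16S,0)$. Since $16\psi(S)\ge\psi(16S)$ and $\psi'\le\lambda$, we have $v\le\frac\lambda2(v_++v_-)$ on $\mathcal U$. Also $v\le Y\le e^{2t}E$ there. Iteration gives
$$v(\mathbb T)\le\sum_{I\in\mathcal S}|I|^sv(I).$$
If $I\in\mathcal S$ and $v(I)>0$, then $J=\hat I$ lies in $\mathcal U$ and $Y(J)\ge Y(I)/2>8t$. Hence $a(J)e^{Y(J)/2}\ge e^{Y(J)/4}\ge Y(I)/8$. Consequently
$$Y(\mathbb T)\le16\,\Gamma_t(\mathcal A_t)+C\sum_{Y(J)>8t}|J|^sa(J)e^{Y(J)/2}.$$
The last sum tends to $0$ as $t\to\infty$, by Lemma 6. So $Y=0$, and $[f]=[1]$ by Proposition 9.

**Necessity.** A cyclic $f$ is cyclic in $H^2$, hence outer. Given $0<\eta\le\frac12$, choose a polynomial $p$ such that $g=pf$ has $\|g-1\|\le\eta$. Put
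$$h(I)=\exp\langle\log\min(1,|g|)\rangle_I,\qquad q(I)=(h_+-h_-)^2 .$$
Then $h^2=h_+h_-$. Also $h(\mathbb T)\gtrsim1$, because $|g(0)|\ge\frac12$ and $\|g\|\le\frac32$. By the properties of $\ell$,
$$\tfrac12q(I)\le\langle|g|^2\wedge1\rangle_I-h(I)^2\le d_g(I).$$
Let $F$ be the energy with density $q(I)+q(\hat I)$, where $q(\hat{\mathbb T}):=0$. By Lemma 4, $F(\mathbb T)\lesssim\eta^2$.

Take $t$ so large that $h(\mathbb T)\ge e^{-t/2}$ and $\|p\|_\infty e^{-t}\le\frac12e^{-t/2}$. Then $H=\max(h-\frac12e^{-t/2},0)$ vanishes on $\mathcal A_t$. Let $S$ be the function attached to a finite family $\mathcal A\subset\mathcal A_t$, and put $R=S/t\le1$. Off $\mathcal A$, for some $c=c(\alpha)>0$,
$$R\le\tfrac12\sum_\pm\psi(R_\pm)\le\tfrac\lambda2\sum_\pm\frac{R_\pm}{1+cR_\pm}.$$
Since $(H-H_\pm)^2\le q$, Cauchy–Schwarz gives
$$\frac{H^2R_\pm}{1+cR_\pm}\le H_\pm^2R_\pm+\frac qc .$$
So $H^2R\le\frac\lambda2\sum_\pm(H_\pm^2R_\pm+q/c)$ at every arc. As $R$ vanishes on deep generations, iteration gives $H^2R\lesssim F$.

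Let $I$ be a maximal arc with $h(I)<e^{-t/2}$. Then $H(\hat I)\ge\frac12e^{-t/2}$, so
$$e^{-t}R(I)\lesssim H(I)^2R(I)+q(\hat I)\lesssim F(I).$$
Put $y=\log(1+2F/h^4)$. Using $t\min(1,x)\le\log(1+e^tx)$ and $h(I)^4<e^{-2t}$, we obtain, for some $C\ge1$,
$$S(I)\le Ct\min(1,e^tF(I))\le C\log\big(1+e^{2t}F(I)\big)\le Cy(I).$$

We have $\frac12(h_+^4+h_-^4)\le h^4+2q$. So the computation (11), with $h^4$ in place of $a$, shows that $y$ is a supersolution for $n=0$. Hence so is $Cy$. Arcs contained in none of the maximal arcs above are not in $\mathcal A$, so $S$ is a subsolution there. Induction upwards from deep generations gives
$$S(\mathbb T)\le Cy(\mathbb T)\lesssim\eta^2 .$$
Thus $\limsup_t\Gamma_t(\mathcal A_t)\lesssim\eta^2$, and $\eta$ is arbitrary. ∎

## 8. Proof of Corollary D

Let $f$ be Lipschitz and outer. If the closure of $I$ misses $Z$, then $a_f$ is bounded below on the arcs inside $I$. Since $\psi(y)\le\lambda y$ and $Y_f\le E_f/a_f$,
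$$|I|^sY_f(I)\le\sum_{J\in\mathcal T_k,\,J\subseteq I}|J|^sY_f(J)\to0 .$$
So $Y_f$ is supported on the arcs whose closures meet $Z$.

Conversely, let $Y$ be a solution for $\nu=0$ supported on those arcs. Then $a_f(I)\min(1,Y(I))\le C_f|I|^2$, and $|I|^2$ is an energy. So $Y\le Y_f$ by Lemma 7. By Theorem C, $f$ is cyclic exactly when $Y_f=0$. This proves the first assertion.

For the example we use a dyadic variant of the sets in [8, 12]. Start from $\mathbb T$ and choose integers $g_j\ge2$. At stage $j=1,2,\dots$, keep only left children for $g_j$ generations. Then keep both children for $2^{g_1+\dots+g_j-j}$ generations. Let $Z$ be the intersection, over all generations, of the closed unions of the kept arcs. The closure of every kept arc meets $Z$.

After the first part of stage $j$, the number of arcs does not depend on $g_j$, and their lengths are at most $2^{-g_j}$. So $Z$ has logarithmic capacity zero if $g_j$ grows fast enough.

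Let $m_k$ be the total length kept in generation $k$. During stage $j$ we have $m_k\le4^{1-j}$, and the sum of the $m_k$ over that stage lies between $2^{-j}$ and $2^{-j}+4^{1-j}$. Hence
$$\sum_km_k<\infty,\qquad B_k:=\frac1{m_k}\sum_{l>k}m_l\to\infty .$$
The first fact gives $\log\operatorname{dist}(\cdot,Z)\in L^1$. By the Taylor–Williams theorem [20], every closed set with this property is the exact zero set of an outer function $f\in A^\infty(\mathbb D)$.

Fix $\alpha\in(0,1]$ and choose $k_0$ with $\phi(1)B_k\ge1$ for $k\ge k_0$. Let $Y_0$ be the indicator of the kept arcs of generation at least $k_0$. Let $Y_1$ equal $B_k$ on the kept arcs of generation $k$, and $0$ elsewhere. For $\nu=0$ we have $Y_0\le Y_1$, $Y_0\le\mathcal RY_0$ and $\mathcal RY_1\le Y_1$. Monotone iteration gives a nonzero solution supported on the kept arcs. So $f$ is not cyclic in $D_\alpha$, and hence not for any larger exponent. ∎

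**Remark (the ball).** Let $f$ be this example. In the spaces $D_\beta(\mathbb B_n)$ of [21], the norm of $g(z_1)$ is comparable to the norm of $g$ in $D_{\beta-n+1}$, and setting $z_2=\dots=z_n=0$ is contractive. So $f(z_1)\in A^\infty(\mathbb B_n)$ is cyclic exactly when $\beta\le n-1$, although its zero set has Hausdorff dimension zero. For functions holomorphic across the sphere with a nonempty finite zero set, the threshold is $\beta\le n$. The dimension criterion of [18, 21] therefore does not extend to smooth functions. We do not characterize general cyclic vectors on the ball for $n\ge2$.
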